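\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\DD}{{\mathcal D}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A B\'ezout Theorem for\\ Anomalous Subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $G$ be a complex semiabelian variety of dimension $n\geq 2$, for instance the torus $\Gm^n$, and $X\subset G$ a closed algebraic subset. By a subgroup we mean a connected algebraic subgroup. An irreducible $Y\subset G$ lies in a coset of a unique smallest subgroup $H_Y$, and
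$$
\delta(Y):=\dim H_Y-\dim Y
$$
is its {\it defect}. We call $Y\subset X$ {\it optimal} if $\dim Y>0$ and $\delta(Y')>\delta(Y)$ for every irreducible $Y\subsetneq Y'\subset X$. These are the positive dimensional geodesic--optimal subvarieties of \cite{hp}. They include the maximal anomalous subvarieties of \cite{bmz}. The structure theorem, also known as the weak or geometric Zilber--Pink theorem, asserts that only finitely many subgroups occur as $H_Y$ with $Y$ optimal.

Suppose that $X$ is given by equations of degree $d$. How many subgroups occur, and how large are the degrees of $Y$, of $H_Y$ and of the locus swept out by the $Y$? B\'ezout's theorem does not answer this, since $Y$ is cut out of $X$ by a coset whose degree is one of the unknowns. That degree can be far larger than $d^n$.

\begin{exmp}\label{big.exmp}
Fix $1\leq h<n$ and a large integer $q$, and put $Q=q^{n-1}$. Let $(m_{ij})$ be the $n\times h$ matrix with first column $(1,Q,q,q^2,\dots,q^{n-2})$ and $j$th column $e_j+Qe_{j+1}$ for $j\geq 2$. Consider the curve $Y\subset \Gm^n\subset\PP^n$ given by
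$$
x_i=\prod_{j=1}^h(t-j)^{m_{ij}},\qquad i=1,\dots,n.
$$
Then $\deg Y\geq Q$ and $\deg H_Y\geq (Q/2)^h$. Nevertheless $Y$ is a component, hence an optimal subvariety, of a set $X$ defined in degree $d=9\,n!\,q$. For $h\leq n-2$ one can instead arrange that $Y$ is optimal on a surface which lies in no proper coset. The details are in (\ref{exmp.pf}).

Starting with fewer variables and multiplying by $\Gm^{s-1}$, we get for all $1\leq s\leq h<n$ optimal subvarieties with $\dim Y=s$, $\dim H_Y=h$ and
$$
\deg Y\geq c_n\, d^{n-s},\qquad \deg H_Y\geq c_n\, d^{(n-s)(h-s+1)},
$$
where $c_n>0$. At the other extreme, the set $x_1^d=\cdots=x_{n-s}^d=1$ consists of $d^{n-s}$ optimal subvarieties of dimension $s$.
\end{exmp}

The structure theorem is due to \cite{poizat, zilber, bmz} for tori, to \cite{remond} for abelian varieties and to \cite{kirby} for semiabelian varieties. Another proof is in \cite{hp}, and Shimura varieties are treated in \cite{dr}. Most of these arguments give no bounds. The one in \cite{bmz} is effective, but I do not know of any earlier estimate with the exponents of (\ref{big.exmp}). For the related problem of counting maximal torsion cosets, the correct order $d^n$ was found in \cite{martinez}. The result closest to ours is the following.

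\begin{thm}\label{bd.thm}\cite{bd}
For every Shimura variety $S$ there is a polynomial $f_S$ with the following property. If $X\subset S$ is irreducible, then its weakly optimal subvarieties have degree at most $f_S(\deg X)$, and they are parametrized by families of complexity at most $f_S(\deg X)$.
\end{thm}

The degree of $f_S$ is not specified. The proof writes down equations for the families by means of multiplicity estimates, and then applies B\'ezout's theorem to these equations of high degree.

Here we show that optimal subvarieties obey the same bounds as the irreducible components of $X$, up to a constant depending only on $n$. For tori this determines the exact exponent of $d$ for $Y$, for $H_Y$ and for the total degree of the families.

\begin{defn}\label{fam.defn}
Fix a smooth projective equivariant compactification $\bar G$ and a very ample line bundle $L$ such that $T_{\bar G}\otimes L$ is globally generated. The last condition is automatic for $\Gm^n\subset\PP^n$ and for abelian varieties. Degrees are those of closures in $\bar G$ with respect to $L$.

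For a subgroup $H$ and $s\geq 1$ consider the closed set
$$
X(H,s):=\{x\in X: \dim_x(X\cap xH)\geq s\}.
$$
An {\it optimal family} is a triple $(H,s,Z)$, where $Z$ is an irreducible component of $X(H,s)$ containing an optimal $Y$ with $H_Y=H$ and $\dim Y=s$. Every optimal $Y$ belongs to such a family. Note that $Y$ is an irreducible component of $X\cap yH_Y$ for $y\in Y$.
\end{defn}

\begin{thm}[B\'ezout theorem for optimal subvarieties]\label{main.thm}{\ }

Let $X\subset G$ be the common zero set of some sections of $L^d$.
\begin{enumerate}
\item Every optimal $Y\subset X$ of dimension $s$ satisfies
$$
\deg Y\leq 2^{n^2}\deg G\cdot d^{n-s}.
$$
\item Summing over all optimal families $(H,s,Z)$, we have
$$
\sum d^{\dim Z}\deg Z\leq 2^{n^4}\deg G\cdot d^{n}.
$$
In particular, at most $2^{n^4}\deg G\cdot d^{n-s}$ subgroups occur as $H_Y$ with $Y$ optimal of dimension $\geq s$.
\item Let $G=\Gm^n\subset \PP^n$ and $L={\mathcal O}(1)$. If $Y$ is optimal, $\dim Y=s$ and $\dim H_Y=h$, then
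$$
\deg H_Y\leq \bigl(n\,2^{n^2}d^{n-s}\bigr)^{h-s+1}.
$$
\end{enumerate}
\end{thm}

\begin{rem}
By (\ref{big.exmp}), the exponent of $d$ in each of the three displayed inequalities is best possible for all $1\leq s\leq h<n$. The constants are probably too large.

If $X$ is irreducible, one can always take $d=\deg X$. The structure theorem is not used below, so it is reproved along the way. Nothing is claimed about isolated points of intersection with subgroups, which are the subject of the arithmetic part of the Zilber--Pink conjecture.
\end{rem}

In applications one usually removes all subvarieties of small defect from $X$. For $s\geq 1$ let $X_{s,e}$ be the union of all irreducible $Y\subset X$ with $\dim Y\geq s$ and $\delta(Y)\leq e$. Thus $X_{1,0}$ is the union of the positive dimensional cosets in $X$. If $X$ is irreducible of codimension $e+1$, then $X_{1,e}$ is the anomalous locus $X\setminus X^{oa}$ of \cite{bmz}.

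\begin{cor}[Degree of the anomalous locus]\label{anom.cor}{\ }

In the situation of (\ref{main.thm}), the set $X_{s,e}$ is closed, and the degrees of its $j$-dimensional components add up to at most $2^{n^4}\deg G\cdot d^{n-j}$.
\end{cor}

Proof. Every positive dimensional irreducible subvariety of $X$ lies in an optimal one whose defect is not larger. Conversely, if $(H,s',Z)$ is an optimal family, then each point of $Z$ lies on a subvariety of $X$ of dimension $\geq s'$ and defect $\leq \dim H-s'$. So $X_{s,e}$ is the union of those $Z$ for which $s'\geq s$ and $\dim H-s'\leq e$. Now use (\ref{main.thm}.2).\qed
\medskip

On a Shimura variety one defines $\delta(Y)$ and $X_{s,e}$ in the same way, with weakly special subvarieties in place of cosets. For these loci we obtain the B\'ezout exponent too. We do not estimate the individual members of a moving family in this case.

\begin{thm}\label{shim.thm}
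Let $S$ be a connected Shimura variety of neat level and dimension $n$, with a fixed embedding into a projective space. There is a constant $C$ with the following property. If $X\subset S$ is cut out by forms of degree $d$, then for all $s\geq 1$ and $e\geq 0$ the irreducible components $Z$ of the Zariski closure of $X_{s,e}$ satisfy
$$
\sum d^{\dim Z}\deg Z\leq C\cdot d^n.
$$
\end{thm}

Both theorems come from an estimate for the excess intersections of a variety with the leaves of a foliation. It sharpens the polynomial bounds of \cite{bin22, bd}.

\begin{thm}\label{fol.thm}
Let $M$ be a smooth projective variety of dimension $N$ and $A$ a very ample line bundle such that $T_M\otimes A$ is globally generated. Let $U\subset M$ be Zariski open and $F\subset T_U$ an integrable algebraic subbundle. Assume that $F\otimes A$ is generated by sections which extend to sections of $T_M\otimes A$. Let $R\subset U$ be the common zero set of some global sections of $A$. Then for $s\geq 1$ the set
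$$
R(F,s):=\{p\in R:\dim_p\bigl(R\cap(\mbox{local leaf of $F$ at $p$})\bigr)\geq s\}
$$
is Zariski closed in $U$, and the $A$-degrees of its irreducible components add up to at most $2^{N^2}(A^N)$.
\end{thm}

\begin{say}[Plan of the proofs]\label{plan}{\ }

One could try to prove (\ref{fol.thm}) by replacing $R$ with the locus where it is singular or too tangent to $F$, and repeating. The degree is then raised to a power at each step. We keep $R(F,s)$ inside limits of smooth complete intersections instead. On a smooth complete intersection, tangency is detected by one Jacobian equation, and the degrees of the successive equations grow only by a constant factor. Limits of complete intersections were used in this way in \cite{bin17} to count solutions of ordinary differential equations. The two step passage to the limit in (\ref{prop.pf}) also comes from there.

The same argument bounds the degree of the variety of tangent planes of each component. This is what gives (\ref{main.thm}.1): the general member of an optimal family turns out to be a component of the locus where a fixed set of invariant $1$-forms vanishes on the tangent planes of $Z$.

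For (\ref{main.thm}.2) we let $\Lie H$ vary over all linear subspaces of $\Lie G$, and show that an optimal family cannot be deformed.

We identify all tangent spaces of $G$ with $\Lie G$. Two facts about $G$ are needed. First, it has only countably many subgroups. Second, we have the theorem of \cite{ax} (see also \cite{kirby}) in the following form. Let $\Omega\subset G$ be a connected, locally closed complex submanifold all of whose tangent spaces lie in a linear subspace $\fa\subset\Lie G$, and let $Y$ be its Zariski closure. Then
$$
\delta(Y)\leq \dim(\fa\cap\Lie H_Y)-\dim\Omega. \eqno{(\mathrm{Ax})}
$$
\end{say}

\begin{say}[Tangent planes]\label{planes}{\ }

We use the notation of (\ref{fol.thm}). Let $k+c=N$. Let $\Gr_k\to M$ be the bundle of $k$-planes in $T_M$ and ${\mathcal N}$ its universal quotient bundle, of rank $c$. The line bundle $\det{\mathcal N}\otimes A^{c}$ is globally generated, and the space
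$$
E_c:=H^0(M,\wedge^cT_M\otimes A^{c+1})
$$
gives sections of $\det{\mathcal N}\otimes A^{c+1}$ which embed $\Gr_k$ into a projective space. Degrees in $\Gr_k$ refer to this embedding. If a subvariety of $\Gr_k$ maps birationally onto its image in $M$, then its degree is at least the $A$-degree of the image.

For a subvariety $V$ of $M$ or $U$ of pure dimension $k$, let $\hat V\subset \Gr_k$ be the closure of the set of tangent planes at the smooth points of $V$. Set
$$
\Sigma_k:=\{(p,T)\in\Gr_k: p\in R,\ \dim(T\cap F_p)\geq s\}.
$$
An irreducible $V\subset M$ of dimension $k$ is called {\it tangential} if $(v,T_vV)\in\Sigma_k$ for general $v\in V$.
\end{say}

\begin{lem}\label{lin.lem}
Let $(p,T)\in \Gr_k\setminus\Sigma_k$ with $p\in U$. Then some $\sigma\in E_c$ vanishes on $\Sigma_k$ but not at $(p,T)$.
\end{lem}

Proof. Let $r$ be the dimension of the image of $F_p$ in $T_pM/T$. Choose sections $\xi_1,\dots,\xi_c$ of $T_M\otimes A$ which give a basis of $T_pM/T$, such that $\xi_1,\dots,\xi_r$ lie in $F\otimes A$ over $U$. Take $\sigma=f\,\xi_1\wedge\cdots\wedge\xi_c$, where $f\in H^0(M,A)$ and $f(p)\neq 0$. If $p\notin R$, we can choose $f$ to vanish on $R$. If $p\in R$, then $r>\rank F-s$. So $\xi_1,\dots,\xi_r$ are linearly dependent modulo every plane in $\Sigma_k$.\qed

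\begin{prop}\label{tang.prop}
There are only finitely many maximal tangential subvarieties $W\subset M$, and $\sum \deg \hat W\leq 2^{N^2}(A^N)$.
\end{prop}

We first deduce the theorems from this, and prove it in (\ref{prop.pf}).

\begin{say}[Proof of (\ref{fol.thm})]\label{fol.pf}{\ }

Locally the leaves of $F$ are the fibers of a holomorphic submersion $\phi$. Let $W$ be tangential. By the constant rank theorem, the fibers of $\phi|_W$ have dimension $\geq s$ at general points. Fiber dimension is upper semicontinuous, so $W\cap U\subset R(F,s)$.

Conversely, a point of $R(F,s)$ lies on an irreducible analytic germ of dimension $\geq s$ contained in $R$ and in a leaf. Let $W$ be the Zariski closure of this germ. Then $\dim(T_wW\cap F_w)\geq s$ on a Zariski dense set of smooth points $w$, so $W$ is tangential.

Thus $R(F,s)$ is the union of the sets $W\cap U$ with $W$ maximal tangential. By (\ref{tang.prop}) it is closed, these are its irreducible components, and the degree bound holds.\qed
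\end{say}

\begin{say}[Proof of (\ref{main.thm}.1)]{\ }

Put $H=H_Y$ and $h=\dim H$, and let $Z$ be a component of $X(H,s)$ containing $Y$. Take $M=\bar G$, $U=G$, $A=L^d$, $R=X$, and let $F$ be the foliation by cosets of $H$. By (\ref{tang.prop}) and (\ref{fol.pf}),
$$
\deg\hat Z\leq 2^{n^2}d^n\deg G.
$$
Let $B\subset G/H$ be the closure of the image of $Z$, and $\rho:Z\to B$ the projection. The general fiber $Z_b$ has dimension $\geq s$ since $Z$ is tangential. Its dimension is exactly $s$, since $Y$ is a component of a fiber.

We claim that the Gauss map $b\mapsto T_bB\subset\Lie(G/H)$ is generically finite. (For the relation between Gauss maps and stabilizers, compare \cite{gh}.) Otherwise a general $b\in B$ lies on a curve $C_b\subset B$ along which the tangent space of $B$ is constant. Applying (Ax) in $G/H$ to an open piece of $C_b$, we get $\Lie H_{C_b}\subset T_bB$. By countability, one nontrivial subgroup $K$ equals $H_{C_b}$ for a Zariski dense set of $b$. The invariant vector fields in $\Lie K$ are then tangent to $B$, so $KB=B$. Let $H'\subset G$ be the preimage of $K$. Every component of every fiber of $Z\to G/H'$ has dimension $\geq s+\dim K$. A component containing $Y$ is thus strictly larger than $Y$ and has defect $\leq h-s$. This contradicts the optimality of $Y$.

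Let $Z^0\subset Z$ be the open set of smooth points at which $\rho$ is a submersion onto the smooth locus of $B$. Fix a general $b\in B$ and let $\fv\subset \Lie G$ be the preimage of $T_bB$. For $z\in Z^0$ we have
$$
T_zZ\subset \fv\quad\Longleftrightarrow\quad T_{\rho(z)}B=T_bB.
$$
By the claim, this condition defines a finite union of fibers in $Z^0$. One of them is $Z_b\cap Z^0$, which is dense in $Z_b$.

Now apply (\ref{lin.lem}) with $G,\fv,\dim Z$ in place of $R,F,s$. It shows that over $G$ the condition $T\subset\fv$ is given by linear equations. Hence the components of $Z_b$ lift birationally to components of a linear section of $\hat Z$. The B\'ezout inequality \cite[12.3.1]{fulton} yields
$$
d^s\deg Z_b\leq \deg\hat Z.
$$

It remains to see that $\deg Y\leq\deg Z_b$. Pick $y\in Y$ on no other component of its fiber. Let $C$ be the normalization of an irreducible curve in $Z$ through $y$ and a general point. Take a component of $Z\times_BC$ which contains the tautological section. Its closure in $\bar G\times C$ is flat over $C$, and its general fiber is a union of components of a general $Z_b$. So the fiber through $y$ has pure dimension $s$ and degree $\leq\deg Z_b$. By the choice of $y$, this fiber contains $Y$.\qed
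\end{say}

\begin{say}[Proof of (\ref{main.thm}.2)]{\ }

Fix $1\leq s\leq h\leq n$. Choose a basis $e_1,\dots,e_n$ of $\Lie G$ such that the span of $e_{h+1},\dots,e_n$ is complementary to the Lie algebra of every $h$-dimensional subgroup. Put $m=h(n-h)$. We identify $(u_{ij})\in\A^m$ with the subspace $\fa$ spanned by the vectors $e_i+\sum_ju_{ij}e_{h+j}$ for $1\leq i\leq h$. Set
$$
M=\bar G\times\PP^m,\quad U=G\times \A^m,\quad A=L^d\boxtimes{\mathcal O}(1),\quad R=X\times\A^m.
$$
Let $F$ be the foliation with leaves $x\exp(\fa)\times\{\fa\}$. The assumptions of (\ref{fol.thm}) hold.

Let $(H,s,Z)$ be an optimal family with $\dim H=h$, let $Y\subset Z$ be as in (\ref{fam.defn}), and put $\fh=\Lie H$. We claim that $Z\times\{\fh\}$ is an irreducible component of $R(F,s)$.

Let $W$ be a component of $R(F,s)$ containing it. On a dense, smooth, Zariski open set $W^0\subset W$, the intersection $T_W\cap F$ is an integrable subbundle of rank $\geq s$. For $p=(x,\fa)\in W^0$ let $\Omega_p$ be its local leaf at $p$, and $Y_p\times\{\fa\}\subset W$ the Zariski closure of $\Omega_p$. By countability there is a subgroup $K$ such that $H_{Y_p}=K$ for all $p$ in a Zariski dense set $D\subset W^0$. Put $\fk=\Lie K$. Let
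$$
\psi:W\to (G/K)\times\A^m
$$
be the projection and $r$ the dimension of its general fiber. After shrinking $D$, we have $\dim Y_p\leq r$ for $p\in D$. So (Ax) gives
$$
\dim K-r\leq\dim(\fa\cap\fk)-s\quad\mbox{for $(x,\fa)\in D$}. \eqno{(*)}
$$

The differential of $\psi$ kills $T_W\cap F$ at the points of $D$, hence on all of $W^0$. So $\psi$ is constant on every $\Omega_p$. Choose a smooth point $y$ of $Y$ on no other component of $X\cap yH$, and a submersion $\phi$ defining $F$ near $p_0=(y,\fh)$. The fibers of the map $(\phi,\psi)$ on $W$ have dimension $\geq s$ at the points of $W^0$, hence also at $p_0$. Near $p_0$, the fiber of $\phi|_W$ through $p_0$ is the $s$-dimensional manifold $Y\times\{\fh\}$. Therefore $\psi$ is constant on $Y\times\{\fh\}$, and so $H\subset K$.

Let $Y'\times\{\fh\}$ be a component of a fiber of $\psi$ with $Y\subset Y'$. Then $\dim Y'\geq r$, and by $(*)$
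$$
\delta(Y')\leq\dim K-r\leq h-s.
$$
Since $Y$ is optimal, $Y'=Y$, and so $r\leq s$. Now $(*)$ says that $\fk\subset\fa$. As $\fh\subset\fk$ and $\dim\fa=h$, we obtain $\fa=\fh$ for every $(x,\fa)\in D$. Thus $W\subset X(H,s)\times\{\fh\}$, and the claim follows.

The $A$-degree of $Z\times\{\fh\}$ is $d^{\dim Z}\deg Z$. Moreover $N=n+m\leq\frac34n^2$ and $(A^N)=\binom Nn d^n\deg G$. There are at most $n^2$ pairs $(s,h)$, so by (\ref{fol.thm}) the sum in (\ref{main.thm}.2) is at most
$$
n^2\,2^{N^2+N}d^n\deg G\leq 2^{n^4}d^n\deg G.\qed
$$
\end{say}

\begin{say}[Proof of (\ref{main.thm}.3)]{\ }

Let $V$ be an irreducible subvariety of dimension $j<h$ in a coset of $H_Y$. Its stabilizer $K$ has dimension $<h$, so $T_yY\not\subset\Lie K$ for general $y\in Y$. A general linear section through $y$ gives an irreducible curve $C\subset Y$, of degree $\leq\deg Y$, which lies in no coset of $K$. Then the closure $V'$ of $V\cdot C$ has dimension $j+1$, and it again lies in a coset of $H_Y$. Coordinatewise multiplication is a linear projection of the Segre embedding, hence
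$$
\deg V'\leq (j+1)\deg V\cdot\deg Y.
$$
Starting with $V=Y$, we reach a coset of $H_Y$ in $h-s$ steps. Thus $\deg H_Y\leq n^{h-s}(\deg Y)^{h-s+1}$, and (\ref{main.thm}.1) finishes the proof.\qed
\end{say}

\begin{say}[Proof of (\ref{shim.thm})]{\ }

Write $S=\Gamma\backslash\DD$, where $\Gamma$ is a neat arithmetic subgroup of an adjoint group ${\bf G}$, and let $\check\DD\supset\DD$ be the compact dual. As in \cite{bd}, we work on the standard principal bundle. We use three known facts. For the first two see \cite[\S\S 4--5]{bd}. The third is the Ax--Schanuel theorem of \cite{mpt}, applied in the weakly special closure of $Y$.
\begin{enumerate}
\item $P:=\Gamma\backslash(\DD\times{\bf G}(\C))$ is an algebraic principal bundle $\pi:P\to S$. The foliation $F$ by the images of the sets $\DD\times\{g\}$ is algebraic, and so is the map $\beta:P\to\check\DD$ given by $\beta[x,g]=g^{-1}x$.
\item There are finitely many irreducible $D_i\subset\check\DD$ such that every weakly special subvariety of $S$ is the image of an open subset of some $gD_i$ with $g\in{\bf G}(\C)$. This open subset is a subdomain of $\DD$, and an arithmetic quotient of it maps finitely onto the subvariety.
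\item Let an irreducible analytic germ $\Omega\subset\DD$ lie in an algebraic subvariety $D\subset\check\DD$, and let $Y\subset S$ be the Zariski closure of its image. Then $\delta(Y)\leq\dim D-\dim\Omega$.
\end{enumerate}

Set $R_i=\pi^{-1}(X)\cap\beta^{-1}(D_i)$ and $s_i=\max\{s,\dim D_i-e\}$. On the leaf $\DD\times\{g\}$, the set $R_i$ is the intersection of $gD_i$ with the preimage of $X$. Therefore
$$
X_{s,e}=\bigcup_i\pi\bigl(R_i(F,s_i)\bigr),
$$
where $\subset$ follows from the second fact and $\supset$ from the third.

Choose a smooth projective compactification $M$ of $P$ on which $\pi$ extends to a morphism to the projective closure of $S$. Choose a very ample $A_0$ such that $(M,A_0,F)$ satisfies the assumptions of (\ref{fol.thm}) and every $\beta^{-1}(D_i)$ is cut out by sections of $A_0$. These choices do not depend on $X$.

Then (\ref{fol.thm}) applies to $R_i$ with $A=A_0\otimes\pi^*{\mathcal O}(d)$. Since $\dim S=n$, the number $(A^N)$ is a polynomial of degree $\leq n$ in $d$. Finally, if $W\subset M$ is irreducible and $Z=\pi(W)$ has dimension $j$, then
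$$
\deg_AW\geq \bigl(\pi^*{\mathcal O}(d)^{j}\cdot A_0^{\dim W-j}\cdot W\bigr)\geq d^j\deg Z.\qed
$$
\end{say}

\begin{say}[Limits of complete intersections]\label{limits}{\ }

We return to the notation of (\ref{planes}). Limits of compact sets are taken in the Hausdorff metric. We need two standard consequences of the compactness of the Chow variety. Let $V_j$ be projective varieties of pure dimension $k\geq 1$ and degree $\leq\Delta$ in a fixed projective space, converging to a set $V$.
\begin{enumerate}
\item $V$ is a variety of pure dimension $k$ and degree $\leq\Delta$.
\item Let $\sigma_j\to\sigma$ be linear forms, where $\sigma$ does not vanish on any component of $V$. Then $V_j\cap(\sigma_j=0)$ converges to $V\cap(\sigma=0)$.
\end{enumerate}
The second holds because the Chow form of a proper hyperplane section is obtained by substituting the hyperplane into the Chow form.

A {\it complete intersection of level $c$} is a set $(f_1=\cdots=f_c=0)\subset M$ of pure codimension $c$, where $f_i\in H^0(M,A^{a_i})$ and $a_i=4^{i-1}$. It is {\it smooth} if the $df_i$ are linearly independent along it. A {\it $c$-limit} is a limit of smooth complete intersections of level $c$.

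A limit of $c$-limits is again a $c$-limit. By the Bertini theorem and (\ref{limits}.2), every complete intersection of level $c$ is a $c$-limit.
\end{say}

We need to compare the tangent planes of a limit with those of the approximating varieties, and with those of its subvarieties.

\begin{lem}\label{lim.lem}
Let $c<N$ and let $\Theta$ be a $c$-limit. There are smooth complete intersections $\Theta_j\to\Theta$ of level $c$ such that the $\hat\Theta_j$ converge to a variety $\Lambda$ of pure dimension $k=N-c$ with
$$
\hat\Theta\subset\Lambda\quad\mbox{and}\quad \deg\Lambda\leq 2^{N^2-N}(A^N).
$$
\end{lem}

Proof. Take any smooth $\Theta_j\to\Theta$ of level $c$, and pass to a subsequence so that the $\hat\Theta_j$ converge. The determinant of the normal bundle of $\Theta_j$ is $A^{a_1+\cdots+a_c}$, and $c+1+\sum a_i\leq 4^c$. Hence
$$
\deg\hat\Theta_j=\Bigl(c+1+\sum a_i\Bigr)^k a_1\cdots a_c\,(A^N)\leq 2^{2ck+c(c-1)}(A^N).
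$$
The exponent equals $N^2-k^2-c\leq N^2-N$. So (\ref{limits}.1) gives the dimension and the degree of $\Lambda$.

Let $v$ be a general point of a component of $\Theta$. Only finitely many planes of $\Lambda$ lie over $v$. We can therefore choose a coordinate polydisc $P'\times P''$ around $v$ in which $\Theta=P'\times\{0\}$, such that the projection to $P'$ is injective on each of these planes. After shrinking the polydisc, it is injective on all planes of $\Lambda$ over the closed polydisc.

For large $j$, the projection $\Theta_j\cap(P'\times P'')\to P'$ is then proper and unramified, with nonempty source. So $\Theta_j$ contains the graph of a holomorphic map $P'\to P''$. These maps tend to $0$ uniformly, and so do their derivatives at $v$. Thus $(v,T_v\Theta)\in\Lambda$.\qed

\begin{lem}\label{whitney.lem}
Let $W\subset V$ be irreducible subvarieties of $M$. For general $w\in W$ there is a point $(w,T)\in\hat V$ with $T_wW\subset T$.
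\end{lem}

Proof. Let $V'\to\hat V$ be a resolution and $\mu:V'\to M$ the induced map. At every $v'\in V'$ the image of $d\mu$ lies in the plane given by $v'$, since this holds on a dense open set. Choose an irreducible $W'\subset V'$ which dominates $W$, and use the generic smoothness of $W'\to W$.\qed

\begin{say}[Proof of (\ref{tang.prop})]\label{prop.pf}{\ }

We show by induction on $c=0,\dots,N-1$ that there is a $c$-limit containing every maximal tangential subvariety of codimension $\geq c$. This suffices. Those of codimension exactly $c$ are then components of this limit, so by (\ref{lim.lem}) they contribute at most $2^{N^2-N}(A^N)$ to the sum. Points are not tangential since $s\geq 1$, and $N\leq 2^N$.

For $c=0$ we take $M$. Let $\Theta$ be the limit obtained for some $c<N-1$, and choose $\Theta_j$ and $\Lambda$ as in (\ref{lim.lem}). Let $\Lambda'\subset\Lambda$ be the union of the $\hat V$, where $V$ runs through the components of $\Theta$ which meet $U$ and are not tangential. By (\ref{lin.lem}) there is a $\sigma\in E_c$ which vanishes on $\Sigma_k$ but on no component of $\Lambda'$.

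Let $W$ be a maximal tangential subvariety of codimension $>c$. It lies in a component $V$ of $\Theta$, and $V$ is not tangential because $W$ is maximal. For general $w\in W$, the point $(w,T)\in\hat V$ given by (\ref{whitney.lem}) is in $\Sigma_k$. Hence $W$ lies in the image of $\Lambda'\cap(\sigma=0)$ in $M$. It remains to find a $(c+1)$-limit containing this image.

The section $\sigma$ may vanish on other components of $\Lambda$, so we perturb it first. Choose $\sigma_l\to\sigma$ in $E_c$ such that no $\sigma_l$ vanishes on a component of $\Lambda$ or of any $\hat\Theta_j$. Choose $t\in H^0(M,A)$ which vanishes on no component of any $\Theta_j$. Only countably many proper subspaces have to be avoided in either case.

If $f_1,\dots,f_c$ are the equations of $\Theta_j$, set
$$
J_{lj}:=t^{4^c-c-1}\,\sigma_l\bigl(d(f_1/t^{a_1}),\dots,d(f_c/t^{a_c})\bigr).
$$
Since $4^c-c-1\geq\sum(a_i+1)$, this is a regular section of $A^{4^c}$. On $\Theta_j\cong\hat\Theta_j$ it is the product of $\sigma_l$ and a nonnegative power of $t$. Thus
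$$
\Theta_{lj}:=\Theta_j\cap(J_{lj}=0)
$$
is a complete intersection of level $c+1$, and it contains the image of $\hat\Theta_j\cap(\sigma_l=0)$.

Fix $l$ and let $j\to\infty$ along a subsequence for which the $\Theta_{lj}$ converge. By (\ref{limits}.2) we obtain a $(c+1)$-limit containing the image of $\Lambda\cap(\sigma_l=0)$, and in particular that of $\Lambda'\cap(\sigma_l=0)$. Now let $l\to\infty$ along a subsequence for which these limits converge. By (\ref{limits}.2), applied to the constant sequence $\Lambda'$, the resulting $(c+1)$-limit contains the image of $\Lambda'\cap(\sigma=0)$.\qed
\end{say}

\begin{say}[Verification of (\ref{big.exmp})]\label{exmp.pf}{\ }

We have $x_1=t-1$, and the largest of the degrees of the polynomials $x_i(t)$ lies between $Q$ and $2Q$. So $\deg Y\geq Q$.

The functions $t-j$ are multiplicatively independent modulo constants. Hence $H_Y$ is the image of the homomorphism $\Gm^h\to\Gm^n$ given by $(m_{ij})$. The first $h$ rows of this matrix have determinant $1$, so the homomorphism is injective. Rows $2,\dots,h+1$ form a matrix with diagonal entries $Q$, in which the other entries of each row add up to at most $Q/2$. Its determinant is therefore at least $(Q/2)^h$ in absolute value. This is the number of points of $H_Y\cap(x_2=\cdots=x_{h+1}=1)$, so $\deg H_Y\geq(Q/2)^h$.

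Put $a=9\,n!$ and $\nu=a(q-1)$. Let $X$ be the zero set of all polynomials of degree $\leq\nu$ which vanish on $Y$, and let $W\supset Y$ be a component of $X$. A polynomial of degree $\leq\nu$ vanishes on $W$ if and only if it vanishes on $Y$. So the restrictions of these polynomials to $W$ form a space of dimension at most $2Q\nu+1\leq 2aq^n$.

The monomials of degree $<q$ have distinct orders of vanishing at $t=1$. They therefore embed $W$ as a nondegenerate subvariety of $\PP^r$, where $r+1=\binom{q-1+n}{n}\geq q^n/n!$. Suppose that $w:=\dim W\geq 2$. The section of its closure by $w$ general hyperplanes spans $\PP^{r-w}$, so its Hilbert function is at least $r-w+1$ in positive degrees. If $V'$ is a general hyperplane section of an irreducible projective variety $V$, the Hilbert functions satisfy $h_V(i)\geq h_V(i-1)+h_{V'}(i)$. For large $q$ this gives
$$
h_W(a)\geq\binom{a+1}{2}(r-w+1)\geq\frac{a^2q^n}{4\,n!}>2aq^n,
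$$
a contradiction. So $Y$ is a component of $X$.

Finally let $h\leq n-2$. Let $X'$ be defined by $n-2$ very general polynomials of degree $\leq\nu+1\leq d$ which vanish on $Y$. This linear system embeds $\Gm^n\setminus X$. So the closure $X''$ of $X'\setminus X$ is an irreducible surface on which no nontrivial character is constant. A component of $X'$ containing $Y$ has dimension $\geq 2$, hence it is not contained in $X$ and must equal $X''$. Since
$$
\delta(X'')=n-2>h-1=\delta(Y),
$$
the curve $Y$ is optimal in $X'$.\qed
\end{say}

\begin{thebibliography}{Griffiths-Harris79}

\bibitem[Ax72]{ax} J. Ax, Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups, Amer. J. Math. 94 (1972) 1195--1204

\bibitem[Binyamini17]{bin17} G. Binyamini, Bezout-type theorems for differential fields, Compositio Math. 153 (2017) 867--888

\bibitem[Binyamini22]{bin22} G. Binyamini, Point counting for foliations over number fields, Forum Math. Pi 10 (2022) e6

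\bibitem[Binyamini-Daw21]{bd} G. Binyamini and C. Daw, Effective computations for weakly optimal subvarieties, arXiv:2105.12760

\bibitem[BMZ07]{bmz} E. Bombieri, D. Masser and U. Zannier, Anomalous subvarieties -- structure theorems and applications, Int. Math. Res. Not. (2007) rnm057

\bibitem[Daw-Ren18]{dr} C. Daw and J. Ren, Applications of the hyperbolic Ax--Schanuel conjecture, Compositio Math. 154 (2018) 1843--1888

\bibitem[Fulton84]{fulton} W. Fulton, Intersection Theory, Springer, 1984

\bibitem[Griffiths-Harris79]{gh} P. Griffiths and J. Harris, Algebraic geometry and local differential geometry, Ann. Sci. \'Ecole Norm. Sup. 12 (1979) 355--452

\bibitem[Habegger-Pila16]{hp} P. Habegger and J. Pila, O-minimality and certain atypical intersections, Ann. Sci. \'Ecole Norm. Sup. 49 (2016) 813--858

\bibitem[Kirby09]{kirby} J. Kirby, The theory of the exponential differential equations of semiabelian varieties, Selecta Math. 15 (2009) 445--486

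\bibitem[Mart\'inez19]{martinez} C. Mart\'inez, The number of maximal torsion cosets in subvarieties of tori, J. Reine Angew. Math. 755 (2019) 103--126

\bibitem[MPT19]{mpt} N. Mok, J. Pila and J. Tsimerman, Ax--Schanuel for Shimura varieties, Ann. of Math. 189 (2019) 945--978

\bibitem[Poizat01]{poizat} B. Poizat, L'\'egalit\'e au cube, J. Symbolic Logic 66 (2001) 1647--1676

\bibitem[R\'emond09]{remond} G. R\'emond, Intersection de sous-groupes et de sous-vari\'et\'es III, Comment. Math. Helv. 84 (2009) 835--863

\bibitem[Zilber02]{zilber} B. Zilber, Exponential sums equations and the Schanuel conjecture, J. London Math. Soc. 65 (2002) 27--44

\end{thebibliography}

\end{document}
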